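\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\calS}{\mathcal S}
\newcommand{\calF}{\mathcal F}
\newcommand{\calC}{\mathcal C}
\newcommand{\calB}{\mathcal B}
\newcommand{\calL}{\mathcal L}
\newcommand{\ol}{\overline}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The global semiclassical limit for DS II]{The global semiclassical limit for the defocusing Davey--Stewartson II system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The defocusing Davey--Stewartson II system (DS II) is an integrable Schr\"odinger flow in two space dimensions. In the semiclassical regime its solutions are observed to break into fast oscillations. The limit has so far been justified only for short times, and the limit of the associated scattering transform has remained open.

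We determine the limit of the scattering transform for general WKB data: its squared modulus converges weakly to the Laplacian of the value of an explicit convex minimization problem. The main tool is a monotonicity inequality for logarithms of Jost functions, which is uniform in the semiclassical parameter.

For radial initial data with a single hump we then show that the mass density of the solution has a weak limit at every time, given by a second problem of the same form. This is a two-dimensional counterpart of the Lax--Levermore theorem. It also holds for the modified Novikov--Veselov equation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The defocusing Davey--Stewartson II system (DS II) and the modified Novikov--Veselov equation (mNV) are cubic dispersive flows in the plane, both linearized by one nonlinear Fourier transform $\calS$. Using $\calS$, Nachman, Regev and Tataru \cite{NRT} proved that DS II is globally well-posed and scatters in $L^2$, and Nachman, Perry and Tataru \cite{NPT} did the same for mNV. The constants in these results depend on the mass, and give no information as the mass tends to infinity. That regime is the semiclassical limit, which is our subject.

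In one space dimension, the semiclassical limit past the breaking time is described by the theory of Lax and Levermore \cite{LL}. It rests on WKB asymptotics for an ordinary differential operator. For DS II this operator is replaced by an elliptic system, and the WKB method fails precisely at those values of the spectral parameter which appear to carry the mass \cite{AKMM}. We avoid that method and obtain the following:
\begin{itemize}
\item a variational formula for the limit of the scattering transform, for general amplitudes and phases;
\item a closed form for this limit when the datum is a radial hump;
\item for such data, the limit of the mass density at all times.
\end{itemize}

\subsection{The DS II flow and the scattering transform}

We identify $\R^2$ with $\C$, and write $\partial,\dbar$ for the complex derivatives and $dz,dk$ for Lebesgue measure. For $0<\eps\le1$, the semiclassical defocusing DS II system is
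\begin{equation}\label{DS}
i\eps q_t+\eps^2(\partial^2+\dbar^2)q+2(V+\bar V)q=0,\qquad \dbar V+\partial|q|^2=0 .
\end{equation}
The constants, which vary in the literature by a rescaling of $q$ and $t$, are matched to the following spectral problem. Given a Schwartz function $q$ and $k\in\C$, the Jost functions $\psi_\pm(z,k)$ are the unique solutions of
\begin{equation}\label{Jost}
\eps\dbar_z\psi_\pm=\pm q\,\ol{\psi_\pm},\qquad \lim_{z\to\infty}e^{-ikz/\eps}\psi_\pm=1 .
\end{equation}
Set $\Psi_1=\frac12(\psi_++\psi_-)$ and $\Psi_2=\frac12(\psi_+-\psi_-)$. The scattering transform, or reflection coefficient, is
\begin{equation}\label{defS}
\calS_\eps q(k)=\frac1{\pi i\eps}\int e^{i\bar k\bar z/\eps}\,\ol{q(z)}\,\Psi_1(z,k)\,dz .
\end{equation}

\subsection{Scaling and the semiclassical regime}

The transform of \cite{NRT,NPT} is $\calS=\calS_1$, and
\[
\calS_\eps q(k)=\calS(q/\eps)(k/\eps).
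\]
So $\eps\to0$ is a large data limit, with mass of order $\eps^{-2}$. After this rescaling, the known results which we need read as follows.

\begin{theorem}[\cite{BC,Sung,Perry,NRT,NPT}]\label{t:known}
Fix $\eps>0$.

a) $\calS_\eps$ extends to a homeomorphism of $L^2$, with $\calS_\eps^{-1}=\calS_\eps$ and $\|\calS_\eps q\|_{L^2}=\|q\|_{L^2}$.

b) If $q$ is Schwartz, then so is $R=\calS_\eps q$, and $\psi_\pm$ are smooth in $(z,k)$. The functions $\tilde\psi_\pm=\Psi_1\pm\ol{\Psi_2}$ are the Jost functions of $R$:
\begin{equation}\label{Jost-k}
\eps\dbar_k\tilde\psi_\pm=\pm R\,\ol{\tilde\psi_\pm},\qquad \lim_{k\to\infty}e^{-ikz/\eps}\tilde\psi_\pm=1 .
\end{equation}

c) The global solution of \eqref{DS} with datum $q_0\in L^2$ is
\begin{equation}\label{flow}
q^\eps(t)=\calS_\eps\big(e^{it\omega/\eps}\calS_\eps q_0\big),
\end{equation}
where $\omega(k)=k^2+\bar k^2$. With $\omega(k)=-(k^3+\bar k^3)$, the same formula gives the global solution of the mNV equation of \cite{NPT} with linear part $\partial_t+\eps^2(\partial^3+\dbar^3)$.
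\end{theorem}

\subsection{The main theorems}

We call a pair of real functions $(A,S)$ \emph{admissible} if
\[
0\le A\in L^1\cap L^2,\qquad S\in H^1_{\loc},\qquad A\nabla S\in L^1 .
\]
For $a,s\ge0$ let
\[
\Lambda_a(s)=\int_0^s\big(\sqrt{\tau^2+16a^2}-\tau\big)\,d\tau ,
\]
and for $k\in\C$ define
\begin{equation}\label{var}
\calF[A,S](k)=\min_{\nabla\phi\in L^2}\int \frac12|\nabla\phi|^2+\Lambda_{A(z)}\Big(\big|\nabla\big(\phi+2\Re(kz)-S\big)\big|\Big)\,dz ,
\end{equation}
where $\phi$ is real. We will see that this problem is strictly convex and has a minimizer $\phi_k$, unique up to constants. Finite measures are said to converge \emph{narrowly} if they converge against all bounded continuous functions.

Our first result concerns the scattering transform.

\begin{theorem}\label{t:direct}
Let $(A,S)$ be admissible, and let $q^\eps-Ae^{iS/\eps}\to0$ in $L^1\cap L^2$ as $\eps\to0$. Then:
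\begin{description}
\item[(i) Reflection coefficient] We have the narrow convergence
\[
|\calS_\eps q^\eps|^2\longrightarrow\frac1{16\pi}\Delta_k\calF[A,S].
\]
\item[(ii) Jost functions] If the $q^\eps$ are Schwartz, then for every $k\in\C$
\[
\nabla\big(2\eps\arg\psi_\pm-2\Re(kz)\big)\rightharpoonup\nabla\phi_k\qquad\text{in }L^2 .
\]
\end{description}
\end{theorem}

In particular the limit in (i) has total mass $\|A\|_{L^2}^2$. The function $\Lambda_a(|p|)$ has a conical point at $p=0$. This allows $\phi_k+2\Re(kz)-S$ to be constant on regions of positive area, which play the role of the forbidden intervals of one-dimensional WKB theory.

To state the second result, call a nonzero Schwartz function $A\ge0$ a \emph{hump} if it is radial and strictly decreasing in $|z|$ wherever it is positive. Its \emph{dual profile} $A^*\ge0$ is defined by
\begin{equation}\label{dual}
\pi A^*(k)^2=\big|\{z:\ A(z)>|k|\}\big| .
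\end{equation}
Thus $A^*(k)$ is the radius at which $A=|k|$ when $0<|k|<A(0)$, and $A^*(k)=0$ when $|k|\ge A(0)$. By Fubini's theorem, $\|A^*\|_{L^2}=\|A\|_{L^2}$.

\begin{theorem}\label{t:flow}
Let $A$ be a hump and $\omega$ a real harmonic polynomial. Let $q^\eps(t)$ be given by \eqref{flow} with $q_0=A$; this includes the solutions of DS II and mNV. Then, as $\eps\to0$:
\begin{description}
\item[(i) Scattering data] $|\calS_\eps A|\to A^*$ strongly in $L^2$.
\item[(ii) Global weak limit] For every $t\in\R$ we have the narrow convergence
\[
|q^\eps(t,z)|^2\longrightarrow\rho(t,z):=\frac1{16\pi}\Delta_z\,\calF[A^*,t\omega](z),
\]
where $z$ and $k$ are interchanged in \eqref{var}.
\item[(iii) Pointwise bound] The limit is a function, and $0\le\rho(t,z)\le A(0)^2$.
\end{description}
\end{theorem}

For the Gaussian $A=e^{-|z|^2}$, part (i) gives $|\calS_\eps A|^2\to\log_+(1/|k|)$ in $L^1$. Note that the datum in Theorem~\ref{t:flow} is exactly $A$; we do not replace its scattering data by an approximation.

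We do not prove the analogue of Theorem~\ref{t:flow}(ii) for general nonradial WKB data. We also do not determine the phase of $\calS_\eps A$, or the fine structure of the oscillations of $q^\eps(t)$.

\subsection{Prior results}

The inverse scattering theory of DS II was developed by Beals and Coifman \cite{BC}, Sung \cite{Sung} and Perry \cite{Perry}, and extended to $L^2$ in \cite{NRT}. In one dimension, the weak limit past breaking was found by Lax and Levermore \cite{LL} for KdV, and by Jin, Levermore and McLaughlin \cite{JLM} for the defocusing NLS hierarchy.

For semiclassical DS II, Carles and Gallo \cite{CG} justified the WKB approximation for analytic data on a short time interval. The later onset of oscillations was studied numerically by Klein and Roidot \cite{KR}, and formal modulation equations appear in \cite{BCLR}.

The closest earlier work is that of Assainova, Klein, McLaughlin and Miller \cite{AKMM}, who posed the semiclassical problem for $\calS_\eps$. They introduced the eikonal equation
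\begin{equation}\label{eik}
\dbar f\,(\partial f-i\partial S)=A^2,
\end{equation}
solved it for large $|k|$, built a formal WKB expansion on it, and treated radial potentials rigorously at $k=0$. Their numerical experiments suggested that, for some potentials, the reflection coefficient has a limit supported where \eqref{eik} has no global solution; see also \cite{KMS}. Theorem~\ref{t:flow}(i) identifies the modulus of this limit for all humps, and in Section~\ref{s:humps} we solve \eqref{eik} globally for all $|k|>A(0)$. Large $|k|$ asymptotics were studied further in \cite{KSS}. To our knowledge, the limit of $|\calS_\eps q^\eps|^2$ was not previously known for any smooth nonzero datum, and there was no result on the limit of \eqref{DS} past breaking.

\subsection{An outline of the paper}

Our approach resembles the one used in \cite[Section 6]{NPT} to invert the Miura map. There a positive zero mode of the Lax operator is replaced by its logarithm. The logarithm solves a Riccati equation and is bounded in $\dot H^1$ directly by the size of the potential, however large or small the zero mode is. Weak limits are then identified by comparing two solutions.

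We take logarithms of the complex Jost functions, in both $z$ and $k$. If $\psi=e^{f/\eps}$, then $\eps\dbar\psi=q\bar\psi$ becomes
\begin{equation}\label{Ric}
\dbar f=q\,e^{-2i\Im f/\eps}.
\end{equation}
For real $f$ this is the relation $q=\dbar f$ which underlies the Miura map. In general $|\dbar f|=|q|$, so the $\dot H^1$ bound is independent of $\eps$. Section~\ref{s:prelim} sets this up.

The difficulty is to pass to the limit on the right of \eqref{Ric}. In Section~\ref{s:mono} we show that the difference of any two limits of solutions has nonnegative Jacobian. Comparison with plane waves then yields a nonlinear Beltrami equation for the limit. In Section~\ref{s:var} we relate this equation to \eqref{var} and prove Theorem~\ref{t:direct}.

For the flow we need the limit of \eqref{Ric} with potential $\calS_\eps A$, which is not known to be of WKB form. In Section~\ref{s:humps} we use the Jost functions themselves, with $z$ as a parameter, in place of the plane waves. Theorem~\ref{t:flow} follows in Section~\ref{s:flow}.

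Several ideas are borrowed. We use the similarity principle \cite{Vekua}, and the comparison argument combines Minty's method \cite{Minty} with Tartar's oscillating test functions \cite{Tartar}. Logarithms of Jost functions in both variables were used by Astala and P\"aiv\"arinta \cite{AP}. The recovery of a nonlinear Beltrami equation from a family of its solutions is studied in \cite{ACFJ}, and such equations occur formally for dispersionless hierarchies in \cite{KMR}.

\section{Preliminaries}\label{s:prelim}

Vectors are identified with complex numbers, so that $\nabla\phi=2\dbar\phi$ for real $\phi$, and $a\cdot b=\Re(\bar ab)$. We denote by
\[
\calC h=\frac1{\pi z}*h,\qquad \calB=\partial\calC,\qquad J(F)=|\partial F|^2-|\dbar F|^2
\]
the Cauchy transform, the Beurling transform and the Jacobian. Recall that $\calB$ is an isometry of $L^2$ and is bounded on $L^p$ for $1<p<\infty$, and that $\calC$ is bounded from $L^1\cap L^2$ to $H^1_\loc$.

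\subsection{The Jost exponents}

\begin{lemma}\label{l:exp}
Let $q$ be Schwartz and $R=\calS_\eps q$.

a) The functions $\nu=\Psi_2/\Psi_1$ and $\tilde\nu=\ol{\Psi_2}/\Psi_1$ take values in the open unit disc, and $\Psi_1=e^{f_0/\eps}$ with $f_0=ikz+\calC_z(q\tilde\nu)$. The exponents
\[
f_\pm=f_0+\eps\log(1\pm\nu),\qquad \tilde f_\pm=f_0+\eps\log(1\pm\tilde\nu)
\]
satisfy $f_\pm=ikz+\calC_z\dbar_zf_\pm$ and $\tilde f_\pm=ikz+\calC_k\dbar_k\tilde f_\pm$.

b) The functions $f_+$ and $f_-+i\pi\eps/2$ solve \eqref{Ric} in $z$ with potential $q$. The functions $\tilde f_+$ and $\tilde f_-+i\pi\eps/2$ solve it in $k$ with potential $R$.

c) We have
\[
|\Im(f_\pm-f_0)|\le\pi\eps/2,\qquad 0\le\max_\pm\Re(f_\pm-f_0)\le\eps\log2,
\]
and likewise for $\tilde f_\pm$.

d) We have $z\nu\to-i\bar R(k)$ as $z\to\infty$. The function $d^\eps(k)=\frac1\pi\int\dbar_zf_+\,dz$ satisfies
\begin{equation}\label{trace}
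i\dbar_kd^\eps=|R|^2+\eps\dbar_k\bar R .
\end{equation}
\end{lemma}

\begin{proof}
For $\alpha\in\C\setminus\{0\}$, the function $\psi=\alpha\Psi_1+\bar\alpha\Psi_2$ solves $\eps\dbar\psi=q\bar\psi$, and $e^{-ikz/\eps}\psi\to\alpha$. Let $h=q\bar\psi/\psi$, with $h=0$ where $\psi=0$. Then $\psi e^{-(ikz+\calC h)/\eps}$ is entire and tends to $\alpha$, so
\begin{equation}\label{sim}
\psi=\alpha e^{(ikz+\calC h)/\eps}.
\end{equation}
Since none of these functions vanishes, $|\Psi_2|\ne|\Psi_1|$ everywhere. The behavior at infinity then gives $|\nu|<1$.

The equations \eqref{Jost} and \eqref{Jost-k} imply
\[
\eps\dbar_z\Psi_1=q\ol{\Psi_2},\qquad \eps\dbar_z\Psi_2=q\ol{\Psi_1},\qquad \eps\dbar_k\Psi_1=R\Psi_2 .
\]
The first of these gives $\Psi_1=e^{f_0/\eps}$, as in \eqref{sim}. Now $\nu$, $\tilde\nu$ and $f_0-ikz$ tend to zero when $z\to\infty$, and also when $k\to\infty$; for $f_0$ the latter holds by dominated convergence. As $\psi_\pm=e^{f_\pm/\eps}$ and $\tilde\psi_\pm=e^{\tilde f_\pm/\eps}$, parts (a) and (b) follow from the equations and Liouville's theorem. Part (c) follows from $|\nu|<1$.

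For (d), write $e^{-ikz/\eps}\Psi_2=\eps^{-1}\calC(e^{-ikz/\eps}q\ol{\Psi_1})$ and compare with \eqref{defS} to get the limit of $z\nu$. Let
\[
[u]_n=\frac1\pi\int_{|z|<n}\dbar_zu\,dz ,
\]
which by Stokes' theorem is the mean of $zu$ over the circle $|z|=n$. From $\dbar_kf_0=R\nu$ we get $\dbar_k[f_0]_n=R[\nu]_n$. Both brackets are bounded uniformly in $n$ and $k$, because $|\dbar_zf_0|\le|q|$ and $\eps|\dbar_z\nu|=|q|(1-|\nu|^2)$. As $n\to\infty$ we have $[\nu]_n\to-i\bar R$ and $[f_+-f_0]_n\to-i\eps\bar R$, and \eqref{trace} follows.
\end{proof}

We call a family of Schwartz functions $q^\eps$ \emph{tight} if it is bounded in $L^2$ and
\[
\lim_{n\to\infty}\limsup_{\eps\to0}\int_{|z|>n}|q^\eps|\,dz=0 .
\]
For a tight family and a fixed $k$, every sequence $\eps\to0$ has a subsequence along which $\dbar f^\eps_\pm\rightharpoonup h_\pm$ weakly in both $L^1$ and $L^2$. Along it,
\begin{equation}\label{compact}
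f_\pm^\eps\rightharpoonup ikz+\calC h_\pm\quad\text{in }H^1_\loc,\qquad d^\eps(k)\to\frac1\pi\int h_+\,dz .
\end{equation}

\subsection{The structure function}

For $a>0$ define
\[
H_a(\xi)=\begin{cases}a^2/\xi,&|\xi|\ge a,\\ \bar\xi,&|\xi|\le a,\end{cases}
\]
and set $H_0=0$. Then $|H_a|\le a$ and $H_a$ is $1$-Lipschitz. Its differential has norm less than one outside the closed disc of radius $a$, so
\begin{equation}\label{strict}
|H_a(\xi)-H_a(\zeta)|<|\xi-\zeta|\qquad\text{if }|\zeta|>a,\ \xi\ne\zeta .
\end{equation}

\begin{lemma}\label{l:max}
If $|w-a^2/\zeta|\le|\xi-\zeta|$ for a dense set of $\zeta$ in $\{|\zeta|>a\}$, then $w=H_a(\xi)$.
\end{lemma}

\begin{proof}
If $|\xi|\ge a$, let $\zeta\to\xi$. Otherwise let $\zeta$ tend to the two endpoints $\zeta_1,\zeta_2$ of a chord through $\xi$. Then $|w-\bar\zeta_j|\le|\bar\xi-\bar\zeta_j|$ for $j=1,2$, and these two discs meet only at $\bar\xi$.
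\end{proof}

\section{Monotonicity and the Limit Equation}\label{s:mono}

In this section we compare two solutions of \eqref{Ric}, uniformly in $\eps$. The right hand sides agree wherever the imaginary parts differ by a multiple of $\pi\eps$. The point is that these level sets alone determine the limiting Jacobian.

\begin{proposition}\label{p:mono}
Let $q^\eps$ and $\gamma^\eps$ be bounded in $L^2_\loc$. Along a sequence $\eps\to0$, suppose that $f^\eps\rightharpoonup f$ and $g^\eps\rightharpoonup g$ in $H^1_\loc$, where
\[
\dbar f^\eps=q^\eps e^{-2i\Im f^\eps/\eps},\qquad \dbar g^\eps=q^\eps e^{-2i\Im g^\eps/\eps}+\gamma^\eps .
\]
Then for $0<\delta\le1$ and $0\le\chi\in C_c^\infty$,
\begin{equation}\label{mono}
\int\chi J(f-g)\ge-8\pi\limsup_{\eps\to0}\int\chi\big(\delta|q^\eps|^2+\delta^{-1}|\gamma^\eps|^2\big).
\end{equation}
In particular, if $\gamma^\eps=0$ then $|\dbar(f-g)|\le|\partial(f-g)|$ a.e.
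\end{proposition}

\begin{proof}
Let $F^\eps=f^\eps-g^\eps$ and $\theta=\Im F^\eps/\eps$. Then
\[
|\dbar F^\eps|\le2|q^\eps||\sin\theta|+|\gamma^\eps| .
\]
Choose a continuous $\pi$-periodic function $\eta$ of mean one, with $0\le\eta\le\pi/\delta$, supported within distance $\delta$ of $\pi\mathbb Z$. Let $N$ be a primitive of $\eta$, and set
\[
\hat F^\eps=\Re F^\eps+i\eps N(\theta).
\]
Since $N(\theta)-\theta$ and $N'$ are bounded, $\hat F^\eps\rightharpoonup f-g$ in $H^1_\loc$. Hence $J(\hat F^\eps)\to J(f-g)$ in distributions, by the weak continuity of Jacobians. On the other hand,
\[
J(\hat F^\eps)=\eta(\theta)J(F^\eps)\ge-\eta(\theta)|\dbar F^\eps|^2\ge-\frac\pi\delta\big(8\delta^2|q^\eps|^2+2|\gamma^\eps|^2\big).
\]
This gives \eqref{mono}. For the last assertion let $\delta\to0$.
\end{proof}

We say that a family $q^\eps$ is \emph{of type $(A,S)$} if every weak $H^1_\loc$ limit $f$ of solutions of \eqref{Ric} with potentials $q^\eps$, along any sequence $\eps\to0$, satisfies
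\begin{equation}\label{Bel}
\dbar f=H_A(\partial f-i\partial S)\qquad\text{a.e.}
\end{equation}
Where $|\partial f-i\partial S|\ge A$, this is the eikonal equation \eqref{eik}.

\begin{proposition}\label{p:type}
If $(A,S)$ is admissible and $q^\eps-Ae^{iS/\eps}\to0$ in $L^2$, then $q^\eps$ is of type $(A,S)$.
\end{proposition}

\begin{proof}
Fix constants $a\ge0$ and $b,\zeta\in\C$ with $|\zeta|>a$, and let $E=e^{(\zeta z+a^2\bar z/\zeta)/\eps}$. The function $\psi=E+(a/\bar\zeta)\bar E$ solves $\eps\dbar\psi=a\bar\psi$. Its exponent
\[
\eps\log\psi=\zeta z+\frac{a^2}\zeta\bar z+\eps\log\Big(1+\frac a{\bar\zeta}\frac{\bar E}E\Big)
\]
has uniformly bounded gradient. Therefore $g^\eps=\eps\log\psi+\frac i2S+\Re(ibz)$ converges weakly in $H^1_\loc$ to a function $g$ with
\[
\partial g=\zeta+\frac i2(\partial S+b),\qquad \dbar g=\frac{a^2}\zeta+\frac i2(\dbar S-\bar b).
\]
Moreover,
\[
\dbar g^\eps=ae^{iS/\eps}e^{-2i\Im g^\eps/\eps}+\frac i2(\dbar S-\bar b).
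\]
So Proposition~\ref{p:mono} applies with $|\gamma^\eps|\le|q^\eps-ae^{iS/\eps}|+|\partial S-b|$. For any limit $f$ of solutions it gives
\[
J(f-g)\ge-8\pi\Big(\delta A^2+\delta^{-1}\big(|A-a|+|\partial S-b|\big)^2\Big)\qquad\text{a.e.}
\]
Outside a null set this holds for all rational $a,b,\zeta,\delta$ at once. At such a point $z$, fix $|\zeta|>A(z)$, let $a\to A(z)$ and $b\to\partial S(z)$, and then let $\delta\to0$. We obtain
\[
|\dbar f-A^2/\zeta|\le|\partial f-i\partial S-\zeta| ,
\]
and Lemma~\ref{l:max} yields \eqref{Bel}.
\end{proof}

\section{The Variational Problem}\label{s:var}

Here we solve \eqref{Bel} and prove Theorem~\ref{t:direct}. The real part of a solution need not be unique, but its imaginary part and its dipole moment are.

\begin{proposition}\label{p:var}
Let $(A,S)$ be admissible, and write $\calF=\calF[A,S]$.

a) For each $k$ there is a solution of \eqref{Bel} of the form $f=ikz+\calC h$ with $|h|\le A$.

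b) For any such solution, $\phi_k=2\Im\calC h$ is the minimizer in \eqref{var}, which is unique up to constants.

c) The number $d(k)=\frac1\pi\int h\,dz$ does not depend on the solution.

d) We have $\partial_k\calF=4\pi i\,d$ in distributions.

e) We have $ik\,d(k)\to\frac1\pi\|A\|_{L^2}^2$ as $k\to\infty$.
\end{proposition}

\begin{proof}
a) Choose Schwartz functions $q^\eps$ with $q^\eps-Ae^{iS/\eps}\to0$ in $L^1\cap L^2$. They form a tight family, so \eqref{compact} and Proposition~\ref{p:type} give a solution.

\medskip
b) The function $\Lambda_a$ is $4a$-Lipschitz and vanishes at zero, so the integral in \eqref{var} is finite. The function
\[
\Phi_a(p)=\frac12|p|^2+\Lambda_a(|p|)=\int_0^{|p|}\sqrt{\tau^2+16a^2}\,d\tau
\]
is strictly convex. Let $\xi=\partial f-i\partial S$ and $p=\nabla(2\Im f-S)$, so that $p=2i(\bar\xi-h)$.

We claim that $p+4ih$ is a subgradient of $\Phi_A$ at $p$. If $|\xi|\le A$, then $p=0$ and $|4ih|\le4A$, as required. If $|\xi|>A$, then $p$ is a positive multiple of $i\bar\xi$ and
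\[
|p|=2\Big(|\xi|-\frac{A^2}{|\xi|}\Big),\qquad \sqrt{|p|^2+16A^2}=2\Big(|\xi|+\frac{A^2}{|\xi|}\Big).
\]
Hence $\nabla\Phi_A(p)-p=4iA^2\bar\xi/|\xi|^2=4ih$. This proves the claim, which we write as
\begin{equation}\label{subgr}
\Lambda_A(|p+y|)\ge\Lambda_A(|p|)+4ih\cdot y-\frac12|y|^2 ,
\end{equation}
with strict inequality for $y\ne0$.

Next, $\nabla\phi_k+4ih=2i\nabla\Re\calC h$ is a divergence free $L^2$ field. Thus
\begin{equation}\label{EL}
\int(\nabla\phi_k+4ih)\cdot\nabla\varphi=0\qquad\text{whenever }\nabla\varphi\in L^2 .
\end{equation}
By \eqref{subgr} with $y=\nabla\varphi$ and by \eqref{EL}, replacing $\phi_k$ with $\phi_k+\varphi$ strictly increases the integral in \eqref{var}, unless $\nabla\varphi=0$.

\medskip
c) In view of (b), it suffices to show that
\begin{equation}\label{mean}
h\in L^1\cap L^2,\quad \nabla\Im\calC h=0\qquad\Longrightarrow\qquad\int h=0 .
\end{equation}
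In this situation $2h=\nabla\Re\calC h$ is a curl free $L^1$ field. Its Fourier transform is continuous and everywhere parallel to the frequency, so it vanishes at the origin.

By the proof of (a), $d$ is a pointwise limit of continuous functions, hence measurable. It is bounded by $\|A\|_{L^1}/\pi$.

\medskip
d) The function $\calF$ is Lipschitz, with constant $8\|A\|_{L^1}$. Suppose first that $A$ is supported in a disc $B$. Given $k$ and $k'$, put $c=2\ol{(k'-k)}$ and $\varphi=\phi_{k'}-\phi_k$. Using \eqref{subgr} on $B$ with $y=\nabla\varphi+c$, and then \eqref{EL}, we get
\[
\calF(k')-\calF(k)\ge c\cdot4\pi i\,d(k)+\frac12\int_{\C\setminus B}|\nabla\varphi|^2-c\cdot\int_B\nabla\varphi-\frac12|B||c|^2 .
\]
By the divergence theorem and the trace and Poincar\'e inequalities on an annulus, $|\int_B\nabla\varphi|\le C\|\nabla\varphi\|_{L^2(\C\setminus B)}$. Therefore
\[
\calF(k')-\calF(k)\ge2\Re\big(4\pi i\,d(k)(k'-k)\big)-C|k'-k|^2 ,
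\]
and $\partial_k\calF=4\pi i\,d$ wherever $\calF$ is differentiable.

In general, replace $A$ by $A\mathbf 1_{|z|<n}$, and let $h_n,d_n,\calF_n$ be the corresponding objects. For fixed $k$, the integral in \eqref{var} changes by at most
\[
4\int_{|z|>n}A\big(|\nabla\phi|+2|k|+|\nabla S|\big),
\]
which tends to zero uniformly for $\nabla\phi$ in bounded subsets of $L^2$. Since $|h_n|\le A$, it follows that $\calF_n(k)\to\calF(k)$ and that $2\Im\calC h_n$ is a minimizing sequence for \eqref{var}. If $h_\infty$ is a weak limit point of $h_n$, then $2\Im\calC h_\infty$ is a minimizer, by convexity. Now (b) and \eqref{mean} give $\int h_\infty=\pi d(k)$. So $d_n\to d$ boundedly, and the identity passes to the limit.

\medskip
e) Write $\xi=ik+y$, where $y=\calB h-i\partial S$, and let $Y=|y|+A$. Where $Y\le|k|/2$ we have $h=A^2/\xi$, so
\[
|ikh-A^2|\le2A^2Y/|k| .
\]
Elsewhere, $|ikh-A^2|\le|k|A+A^2\le3AY$. Thus for $|k|\ge4$ and $U=\{Y>|k|^{1/2}\}$,
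\[
\int|ikh-A^2|\le2|k|^{-1/2}\|A\|_{L^2}^2+3\|A\|_{L^2(U)}\|\calB h\|_{L^2}+3\int_U\big(A|\partial S|+A^2\big).
\]
Since $\|\calB h\|_{L^2}\le\|A\|_{L^2}$, we have $\mathbf 1_U\to0$ locally in measure as $k\to\infty$. So the right hand side tends to zero.
\end{proof}

We state the consequence in a form which applies to both the direct and the inverse transform.

\begin{proposition}\label{p:limit}
Let $(A,S)$ be admissible. Let $q^\eps$ be a tight family of type $(A,S)$ with $\|q^\eps\|_{L^2}\to\|A\|_{L^2}$. Then both conclusions of Theorem~\ref{t:direct} hold.
\end{proposition}

\begin{proof}
Fix $k$. By Lemma~\ref{l:exp}(b), every limit in \eqref{compact} is a solution as in Proposition~\ref{p:var}(a). Part (b) of that proposition gives conclusion (ii), and part (c) gives $d^\eps(k)\to d(k)$.

The functions $d^\eps$ are uniformly bounded for small $\eps$, and $\calS_\eps q^\eps$ is bounded in $L^2$. So \eqref{trace} and Proposition~\ref{p:var}(d) show that, in distributions,
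\[
|\calS_\eps q^\eps|^2\longrightarrow i\dbar_kd=\frac1{16\pi}\Delta\calF=:\rho .
\]
In particular $\rho$ is a nonnegative measure. Let $\chi\in C_c^\infty$ equal $1$ near the origin. By Proposition~\ref{p:var}(e),
\[
\int\chi(k/n)\,d\rho=-i\int d(k)\,\dbar_k[\chi(k/n)]\,dk\longrightarrow-\frac{\|A\|_{L^2}^2}\pi\int\frac{\dbar\chi}k\,dk=\|A\|_{L^2}^2 .
\]
By Theorem~\ref{t:known}(a), this is also the limit of the total masses. Hence the convergence is narrow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:direct}]
For Schwartz $q^\eps$, combine Propositions~\ref{p:type} and~\ref{p:limit}. In general, by the continuity of $\calS_\eps$ for each fixed $\eps$, we can replace $q^\eps$ by a Schwartz function while changing $q^\eps$ in $L^1\cap L^2$, and $\calS_\eps q^\eps$ in $L^2$, by at most $\eps$.
\end{proof}

\section{The Scattering Data of a Hump}\label{s:humps}

Throughout this section $A$ is a hump and $R^\eps=\calS_\eps A$. Our goal is the following result.

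\begin{theorem}\label{t:hump}
The family $R^\eps$ is tight and of type $(A^*,0)$, and $|R^\eps|\to A^*$ in $L^2$.
\end{theorem}

We first prove tightness. Then we compute the limit of the Jost exponents, and finally we use them as comparison functions in the variable $k$.

\subsection{A bound for large $k$}

\begin{lemma}\label{l:tail}
There are constants $K,C$ such that $|R^\eps(k)|\le C\eps^3|k|^{-4}$ for $|k|\ge K$ and $0<\eps\le1$.
\end{lemma}

\begin{proof}
We construct an approximate Jost function with no reflection, and compare it with the true ones. Let $\|u\|_X=\|\langle z\rangle^2u\|_{H^6}$. Since $H^6$ is an algebra,
\[
\|\mu\,\calB(A\mu')\|_X\lesssim\|\mu\|_X\|\mu'\|_X .
\]
Set $\lambda=|k|/\eps\ge1$. Let $\Pi$ be a smooth cutoff to frequencies at most $\lambda$, with symbol $1$ on frequencies at most $\lambda/2$. On its support, the symbol of $\eps\partial$ has modulus at most $|k|/2$. So $\Pi(ik+\eps\partial)^{-1}$ is $|k|^{-1}$ times a convolution with a Schwartz kernel at scale $\lambda^{-1}$, and has norm $O(|k|^{-1})$ on $X$. For large $|k|$, the contraction principle gives a solution of
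\[
\mu=\Pi(ik+\eps\partial)^{-1}\big(A-\mu\calB(A\mu)\big),\qquad\|\mu\|_X\lesssim|k|^{-1}.
\]
It satisfies
\[
\eps\partial\mu+\mu\big(ik+\calB(A\mu)\big)=A-\gamma,\qquad \gamma=(1-\Pi)\big(A-\mu\calB(A\mu)\big),
\]
where
\[
\|\gamma\|_{L^1\cap L^\infty}\lesssim\|\langle z\rangle^2\gamma\|_{H^2}\lesssim\lambda^{-4}.
\]
For $E=e^{(ikz+\calC(A\mu))/\eps}$ this means that
\[
\eps\dbar E=A\mu E,\qquad\eps\partial(\mu E)=(A-\gamma)E .
\]

Let $\psi$ be $\psi_+$ or $i\psi_-$, and correspondingly let $\alpha$ be $1$ or $i$. As $|\mu|\le\frac12$, we can write
\[
\psi=\beta E+\ol{\beta\mu E},\qquad \beta=\frac{\psi-\bar\mu\bar\psi}{(1-|\mu|^2)E}.
\]
By \eqref{sim} and the decay of $\mu$, the function $\beta$ is bounded and tends to $\alpha$, and $\nabla\beta\in L^p$ for $1<p<\infty$. Also $\beta=\psi/E+O(|z|^{-2})$. The equation $\eps\dbar\psi=A\bar\psi$ becomes
\[
E\,\dbar\beta+\ol{\mu E\,\partial\beta}=\eps^{-1}\ol{\gamma\beta E},
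\]
and hence
\begin{equation}\label{beta}
|\dbar\beta|\le|\mu||\partial\beta|+\eps^{-1}|\gamma||\beta| .
\end{equation}
Since $\partial\beta=\calB\dbar\beta$ and $\|\mu\|_{L^\infty}$ is small, we obtain
\[
\|\nabla\beta\|_{L^p}\lesssim\eps^3|k|^{-4}\|\beta\|_{L^\infty},\qquad p=\tfrac32,\,2,\,3 .
\]
From $\beta-\alpha=\calC\dbar\beta$ we then get $\|\beta\|_{L^\infty}\le2$ for large $|k|$. Returning to \eqref{beta} and using the Cauchy--Schwarz inequality, we find $\|\dbar\beta\|_{L^1}\lesssim\eps^3|k|^{-4}$.

Finally, let $\beta_\pm$ correspond to the two choices of $\psi$. Then
\[
\Psi_2/E=\tfrac12(\beta_++i\beta_-)+O(|z|^{-2}),\qquad\Psi_1/E\to1 .
\]
Averaging $z\Psi_2/E$ over large circles and using Lemma~\ref{l:exp}(d), we get $|R^\eps(k)|\le\frac1{2\pi}\sum_\pm\|\dbar\beta_\pm\|_{L^1}$.
\end{proof}

Together with $\|R^\eps\|_{L^2}=\|A\|_{L^2}$, this shows that $R^\eps$ is tight.

\subsection{An explicit solution of the eikonal equation}

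Fix $k\ne0$ and let $\kappa=|k|$. We regard $A$ as a function of the radius, and cut off its top:
\[
a(s)=\min(A(s),c),\qquad 0<c\le\kappa .
\]
Put $\sigma(s)=sa(s)$, $\sigma_r=\max_{[0,r]}\sigma$ and $I_r=[-2i\sigma_r,2i\sigma_r]$. For $\ell\in\C\setminus I_r$ and $s\le r$ define, with the principal square root,
\[
D(s,\ell)=\ell\sqrt{1+4\sigma(s)^2/\ell^2},\qquad W_r(\ell)=\ell\exp\int_0^r\Big(1-\frac\ell{D(s,\ell)}\Big)\frac{ds}s .
\]
Note that $\Re(\ell/D)>0$. Separation of variables in \eqref{eik} suggests the formula
\begin{equation}\label{ansatz}
f(z)=\ell+\int_0^{|z|}\frac{4\sigma(s)^2}{D(s,\ell)}\frac{ds}s,\qquad\text{where }W_{|z|}(\ell)=ikz .
\end{equation}

\begin{lemma}\label{l:explicit}
a) If $|w|>ra(0)$, then $W_r(\ell)=w$ has exactly one root in $\C\setminus I_r$. If $|w|=ra(0)$, it has at most one. In both cases the root is simple.

b) Near any $z\ne0$ for which a root exists, \eqref{ansatz} defines a $C^1$ function, with
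\begin{equation}\label{jet-z}
z\partial f=\tfrac12\big(D(|z|,\ell)+\ell\big),\qquad\bar z\dbar f=\tfrac12\big(D(|z|,\ell)-\ell\big).
\end{equation}
In particular $|\partial f|>a$ and $\dbar f=a^2/\partial f$.

c) If $c<\kappa$, then $f$ extends to a Lipschitz function on $\C$, with $f=ikz+\calC\dbar f$. On the disc $\{A>c\}$ we have $\partial f=ik$.
\end{lemma}

\begin{proof}
a) For $0\le\tau\le\sigma_r$ write $D_\tau=\ell\sqrt{1+4\tau^2/\ell^2}$ and $\theta(\tau)=\Re(\ell/D_\tau)>0$. Differentiation in $\tau$ shows that
\begin{equation}\label{Jouk}
\ell\exp\int_0^\tau\Big(1-\frac\ell{D_{\tau'}}\Big)\frac{d\tau'}{\tau'}=\frac{\ell+D_\tau}2 .
\end{equation}
Choose $s_1\le r$ with $\sigma(s_1)=\sigma_r$. Because $a$ is nonincreasing, $\sigma'/\sigma\le1/s$ a.e.\ on $(0,s_1)$. So for small $\delta>0$,
\[
\int_\delta^r\theta(\sigma(s))\frac{ds}s\ge\int_\delta^{s_1}\theta(\sigma(s))\frac{\sigma'(s)}{\sigma(s)}\,ds=\int_{\sigma(\delta)}^{\sigma_r}\theta(\tau)\frac{d\tau}\tau .
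\]
Equivalently,
\[
\int_\delta^r\big(1-\theta(\sigma(s))\big)\frac{ds}s\le\log\frac{ra(\delta)}{\sigma_r}+\int_{\sigma(\delta)}^{\sigma_r}\big(1-\theta(\tau)\big)\frac{d\tau}\tau .
\]
Letting $\delta\to0$ and using \eqref{Jouk}, we obtain
\[
|W_r(\ell)|\le\frac{ra(0)}{\sigma_r}\,\frac{|\ell+D_{\sigma_r}|}2 .
\]
The right hand side tends to $ra(0)$ as $\ell$ approaches $I_r$. On the Riemann sphere, $W_r$ is therefore a proper holomorphic map from $\{|W_r|>ra(0)\}$ to $\{|w|>ra(0)\}$. Its only pole is the simple pole at infinity, so it has degree one. If some $w$ with $|w|=ra(0)$ had two roots, counted with multiplicity, then so would nearby values of larger modulus. This proves (a).

\medskip
b) By the implicit function theorem, $\ell$ is a $C^1$ function of $z$. Consider
\begin{equation}\label{gen}
\calL(z,k,\ell)=\ell+\ell\log\frac{ikz}\ell+\int_0^{|z|}\big(D(s,\ell)-\ell\big)\frac{ds}s ,
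\end{equation}
where we take the local branch of the logarithm which equals the exponent in $W_{|z|}$ at the root. The equation for $\ell$ says that $\partial_\ell\calL=0$, and at the root $\calL=f$. So the derivatives of $f$ are those of $\calL$ at fixed $\ell$, which gives \eqref{jet-z}. The last assertion follows from $D^2-\ell^2=4\sigma^2$ and $|D+\ell|>|D-\ell|$.

\medskip
c) By (a), the root exists for all $z\ne0$. For $|\ell|\ge4\sigma_r$ we have
\begin{equation}\label{large}
W_r(\ell)=\ell\exp O\Big(|\ell|^{-2}\int_0^rsa(s)^2\,ds\Big).
\end{equation}
As $a\le\kappa$, this forces $|\ell|\le C\kappa|z|$ at the root. So $\nabla f$ is bounded, by \eqref{jet-z}. The function $\sigma$ is bounded and $sa^2$ is integrable. Hence for large $z$, \eqref{large} and Rouch\'e's theorem give $\ell=ikz+O(|z|^{-1})$, and then $f=ikz+O(|z|^{-1})$. Since $|\dbar f|\le A$, Liouville's theorem yields $f=ikz+\calC\dbar f$. On $\{A>c\}$ the function $a$ is constant, so $W_r=\frac12(\ell+D(r,\ell))$ by \eqref{Jouk}. Thus $z\partial f=ikz$ there.
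\end{proof}

For $|k|>A(0)$ we may take $c=A(0)$, and this is a global solution of \eqref{eik} with $S=0$.

We now take $c=|k|$. Let $\Omega$ be the set of $(z,k)$, with $z,k\ne0$, for which the equation in \eqref{ansatz} has a root with $\Re\ell\ne0$. Denote its slices at fixed $k$ by $\Omega_k$, and the resulting function \eqref{ansatz} by $f^*(z,k)$.

\begin{lemma}\label{l:liquid}
The set $\Omega$ is open and $f^*\in C^1(\Omega)$. Moreover:

a) For each $k\ne0$, the values $\partial_kf^*(z,k)$ with $z\in\Omega_k$ form a dense subset of $\{|\zeta|>A^*(k)\}$, and
\[
\dbar_kf^*=A^*(k)^2/\partial_kf^* .
\]

b) The exponents $f_0^\eps$ of the potential $A$ converge pointwise on $\Omega$ to $f^*$.
\end{lemma}

\begin{proof}
We have $\partial_\kappa\min(A(s),\kappa)=1$ for $s<A^*(k)$, and this derivative vanishes for $s>A^*(k)$. Since $A$ is a hump, $A^*$ is continuous for $k\ne0$. So $W_r(\ell)$ is $C^1$ in $(r,\kappa,\ell)$ for $\Re\ell\ne0$, as is the integral in \eqref{ansatz}. The first assertion follows from Lemma~\ref{l:explicit}(a) and the implicit function theorem.

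\medskip
a) Fix $\ell$ with $\Re\ell\ne0$. The function
\[
r\longmapsto\log\frac{|W_r(\ell)|}{\kappa r}
\]
has derivative $-r^{-1}\Re(\ell/D)<0$, and it decreases from $+\infty$ to $-\infty$. It is positive for $0<r\le A^*(k)$, since there $a=\kappa$ and $|W_r|=\frac12|\ell+D|>\kappa r$. So $\ell$ is the root for exactly one $z$. This $z$ depends continuously on $\ell$ and satisfies $|z|>A^*(k)$. Thus $z\mapsto\ell$ is a homeomorphism from $\Omega_k$ onto $\{\Re\ell\ne0\}$.

Let $D_*=\ell\sqrt{1+4\kappa^2A^*(k)^2/\ell^2}$. The integral in \eqref{gen} depends on $k$ only through $\kappa$, and
\[
\kappa\,\partial_\kappa\int_0^{|z|}(D-\ell)\frac{ds}s=\int_0^{A^*(k)}\frac{4s\kappa^2}{D(s,\ell)}\,ds=D_*-\ell .
\]
Differentiating \eqref{gen} at fixed $\ell$, we obtain
\[
k\,\partial_kf^*=\tfrac12(D_*+\ell),\qquad\bar k\,\dbar_kf^*=\tfrac12(D_*-\ell).
\]
The product of these is $\kappa^2A^*(k)^2$. The map $\ell\mapsto\frac12(D_*+\ell)$ sends $\{\Re\ell\ne0\}$ onto the set $\{|w|>\kappa A^*(k),\ \Re w\ne0\}$. This proves (a).

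\medskip
b) Fix $k\ne0$. Since $|\dbar f^\eps_\pm|=A\in L^1\cap L^\infty$, the functions $f^\eps_\pm-ikz$ are bounded and equicontinuous. By Proposition~\ref{p:type}, every limit point has the form $f=ikz+\calC\dbar f$, with $\dbar f=H_A(\partial f)$. In view of Lemma~\ref{l:exp}(c), it suffices to show that $f=f^*$ on $\Omega_k$.

For $0<\delta\le\kappa/2$, let $f^\delta$ be the function of Lemma~\ref{l:explicit}(c) with $c=\kappa-\delta$. Outside the disc $\{A>c\}$ it solves $\dbar f^\delta=H_A(\partial f^\delta)$. On this disc,
\[
\dbar f^\delta=\frac{c^2}{ik},\qquad H_A(\partial f^\delta)=\frac{\min(A,\kappa)^2}{ik}.
\]
Thus $\|\dbar f^\delta-H_A(\partial f^\delta)\|_{L^2}\le C\delta$. Since $\calB$ is an isometry,
\[
\|\partial f-\partial f^\delta\|_{L^2}=\|\dbar f-\dbar f^\delta\|_{L^2}\le\|H_A(\partial f)-H_A(\partial f^\delta)\|_{L^2}+C\delta .
\]
All these norms are bounded uniformly in $\delta$, so
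\[
\int|\partial f-\partial f^\delta|^2-|H_A(\partial f)-H_A(\partial f^\delta)|^2\,dz\le C\delta ,
\]
where the integrand is nonnegative.

For $z\in\Omega_k$, Hurwitz's theorem shows that the root defining $f^\delta$ converges to the one defining $f^*$ as $\delta\to0$. Hence $\partial f^\delta\to\partial f^*$ on $\Omega_k$. There $a=A$, because $|z|>A^*(k)$, and so $|\partial f^*|>A$. Fatou's lemma and \eqref{strict} now give $\partial f=\partial f^*$ a.e.\ on $\Omega_k$, and then also $\dbar f=\dbar f^*$.

So $f-f^*$ is constant on each of the two components of $\Omega_k$. Let $\ell\to\pm\infty$ along the real axis. By \eqref{large}, $z\to\infty$ and $f^*-ikz\to0$. Since $f-ikz$ also vanishes at infinity, both constants are zero.
\end{proof}

\subsection{The limit equation in $k$}

\begin{proof}[Proof of Theorem~\ref{t:hump}]
Tightness was proved above. Let $Z\subset\C$ be countable and dense, and take any sequence $\eps\to0$. We apply \eqref{compact} to the family $R^\eps$. After passing to a subsequence, for every $z\in Z$ the exponents $\tilde f^\eps_\pm(z,\cdot)$ converge weakly in $H^1_\loc$, and hence strongly in $L^2_\loc$, to functions $\tilde f^z_\pm$.

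By Lemmas~\ref{l:exp}(c) and~\ref{l:liquid}(b), for a.e.\ $k$ with $(z,k)\in\Omega$ we have
\[
\Im\tilde f^z_\pm=\Im f^*(z,\cdot),\qquad\max_\pm\Re\tilde f_\pm^z=\Re f^*(z,\cdot).
\]
Two Sobolev functions have the same gradient a.e.\ on the set where they agree. Consequently, for a.e.\ $k$ and every $z\in Z\cap\Omega_k$,
\begin{equation}\label{oneof}
\nabla_kf^*(z,k)\in\big\{\nabla\tilde f^z_+(k),\ \nabla\tilde f^z_-(k)\big\}.
\end{equation}

Suppose that, along the given sequence, $g$ is a weak $H^1_\loc$ limit of solutions of \eqref{Ric} with potentials $R^\eps$. By Lemma~\ref{l:exp}(b), we can apply Proposition~\ref{p:mono} with $\gamma^\eps=0$ to $g$ and to each $\tilde f^z_\pm$. Using \eqref{oneof}, we find that for a.e.\ $k$,
\[
|\dbar g(k)-\dbar_kf^*(z,k)|\le|\partial g(k)-\partial_kf^*(z,k)|\qquad\text{for all }z\in Z\cap\Omega_k .
\]
By continuity this extends to all $z\in\Omega_k$. Lemmas~\ref{l:liquid}(a) and~\ref{l:max} then give $\dbar g=H_{A^*}(\partial g)$. Thus $R^\eps$ is of type $(A^*,0)$.

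Finally, pass to a further subsequence along which $|R^\eps|\rightharpoonup b$ in $L^2$. From $|\dbar_k\tilde f^\eps_\pm|=|R^\eps|$ we get $|\dbar\tilde f^z_\pm|\le b$ a.e. By \eqref{oneof} and Lemma~\ref{l:liquid}(a),
\[
b(k)\ge\sup_{z\in\Omega_k}|\dbar_kf^*(z,k)|=A^*(k)\qquad\text{a.e.}
\]
On the other hand, $\|b\|_{L^2}\le\|R^\eps\|_{L^2}=\|A^*\|_{L^2}$. So $b=A^*$, and the convergence is strong because the norms agree. As the sequence was arbitrary, $|R^\eps|\to A^*$.
\end{proof}

\section{The DS II and mNV Flows}\label{s:flow}

It remains to evolve the scattering data. Because $\omega$ is harmonic, this amounts to adding a holomorphic function to the solutions of \eqref{Ric}.

\begin{proof}[Proof of Theorem~\ref{t:flow}]
Part (i) is contained in Theorem~\ref{t:hump}.

For part (ii), fix $t$ and write $\omega=P+\bar P$ with $P$ a holomorphic polynomial. The pair $(A^*,t\omega)$ is admissible, since $A^*\in L^2$ has compact support. The family $e^{it\omega/\eps}R^\eps$ is Schwartz and tight, and its $L^2$ norm equals $\|A^*\|_{L^2}$.

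We claim that it is of type $(A^*,t\omega)$. Suppose that $f^\eps\rightharpoonup f$ in $H^1_\loc$, with
\[
\dbar f^\eps=e^{it\omega/\eps}R^\eps e^{-2i\Im f^\eps/\eps}.
\]
Since $\Im(itP)=t\omega/2$, the functions $f^\eps-itP$ solve \eqref{Ric} with potential $R^\eps$. Theorem~\ref{t:hump} gives
\[
\dbar f=H_{A^*}(\partial f-itP')=H_{A^*}(\partial f-it\partial\omega),
\]
as claimed. By \eqref{flow}, part (ii) now follows from Proposition~\ref{p:limit} with $z$ and $k$ interchanged.

For part (iii), choose smooth functions $p^\eps$, compactly supported in the disc $|k|<A(0)$, with $p^\eps-A^*e^{it\omega/\eps}\to0$ in $L^2$. By Theorem~\ref{t:direct}, $|\calS_\eps p^\eps|^2$ also converges to $\rho(t)$. For the potential $p^\eps$, the function $\nu$ of Lemma~\ref{l:exp} is holomorphic outside this disc, is bounded by one, and vanishes at infinity. The Schwarz lemma and Lemma~\ref{l:exp}(d) give $|\calS_\eps p^\eps|\le A(0)$ everywhere. Hence $\rho(t)$ is a function, bounded by $A(0)^2$.
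\end{proof}

\end{document}
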